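\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{qssnonum}{Questions}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\hmu}{\hat{\mu}}
\DeclareMathOperator{\lt}{lt}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\title[Equivariant Reidemeister torsion]{Equivariant Reidemeister torsion, periodic orbits and a conjecture of Ginzburg and G\"urel}
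\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a torsion to the $\Z/p$-equivariant Floer complex of an iterated Hamiltonian diffeomorphism of a simply connected monotone symplectic manifold, and we compute it in two ways. It follows that every pseudo-rotation is balanced, and that every pseudo-rotation of $\C P^n$ has the actions, the iterated indices and the Krein signatures of a true rotation. No non-degeneracy or non-resonance condition is needed. The same computation gives a sharp Poincar\'e--Birkhoff inequality in all dimensions.
\end{abstract}

\maketitle

\section{Introduction and results}

A pseudo-rotation of $\C P^n$ is a Hamiltonian diffeomorphism with exactly $n+1$ periodic points, the least possible number. The simplest examples are the true rotations, given by generic diagonal unitary matrices. There are others, with very different dynamics, see Le Roux--Seyfaddini \cite{LS}. Ginzburg and G\"urel \cite{GG22} conjecture that the difference cannot be seen at the fixed points: the actions and the linearized flows of a pseudo-rotation should always be those of a true rotation.

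The first test of this conjecture is a linear relation. Cap the fixed points so that their indices are $-n,-n+2,\dots,n$. For a true rotation the mean indices then add up to zero, and a pseudo-rotation with this property is called \emph{balanced}. On $S^2$ this says that the two rotation numbers are opposite, which is a form of the Poincar\'e--Birkhoff theorem, see Franks \cite{Fr}. In higher dimensions, Ginzburg--Kerman \cite{GK} proved that the mean indices satisfy some integer relation, on manifolds of minimal Chern number at least $n+1$. In \cite{GG22}, the conjecture is proved for strongly non-degenerate pseudo-rotations which are assumed to be balanced and to satisfy a non-resonance condition. It is also proved there for strongly non-degenerate pseudo-rotations of $\C P^2$, with some exceptions called ghost pseudo-rotations.

In this paper, we prove that all pseudo-rotations are balanced, on $\C P^n$ and on any simply connected monotone manifold. We deduce the conjecture for actions and indices in every dimension. The part of the conjecture that we do not obtain is described in \S\ref{sec:questions}.

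The method comes from Reidemeister torsion \cite{Mi}. Charette \cite{Ch}, extending an argument of Abouzaid--Kragh \cite{AK}, discards the Novikov variable of a monotone Floer-type complex and takes determinants in the resulting finite, cyclically graded complex. He computes them from the leading terms of the differential, and finds the orders of torsion subgroups of homology among the factors. We apply this idea to the equivariant Floer complex, with the ring $\F_p[u]$ in the role of $\Z$. The torsion subgroup then has one summand for each orbit of period $p$.

The equivariant complex and its pair-of-pants product are due to Seidel \cite{Se} and Shelukhin--Zhao \cite{SZ}. They were applied to pseudo-rotations by Shelukhin \cite{Sh20} and \c{C}ineli--Ginzburg--G\"urel \cite{CGG}, in order to find holomorphic spheres. The closest argument to ours is Shelukhin's Smith inequality \cite{Sh22}, which concerns the finite bars of the Floer barcode. Our torsion measures the infinite ones.

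\subsection{Main results}
The following assumption is in force everywhere: \textbf{$(M^{2n},\omega)$ is closed, connected, simply connected and monotone.} Its minimal Chern number is $N$. A capped orbit $\bar x$ has an action $\A(\bar x)$ and a mean index $\hmu(\bar x)$.

We call $\varphi\in\mathrm{Ham}(M,\omega)$ a \emph{pseudo-rotation} if it has exactly $\dim H^*(M;\F_2)$ periodic points, all of them fixed, and if every iterate of each of them has one-dimensional local Floer cohomology over $\F_2$. The degree of that group is written $\mu(\bar x^k)$. If all iterates are non-degenerate, the last condition is automatic and $\mu$ is the Conley--Zehnder index. On $\C P^n$ this definition agrees with the previous one, see \S\ref{sec:cpn}.

The \emph{rotation numbers} of a fixed point $x$ are the irrational $\alpha\in\R/\Z$ such that $e^{2\pi i\alpha}$ is an eigenvalue of the first Krein kind of $d\varphi_x$. They are listed with multiplicity, and there are at most $n$ of them.

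\begin{mainthm}\label{thm:balanced}
Let $\varphi$ be a pseudo-rotation of $M$. Then, for any choice of cappings,
$$\sum_{x\in\Fix\varphi}\hmu(\bar x)=\sum_{x\in\Fix\varphi}\mu(\bar x)\equiv 0\mod 2N.$$
Moreover, among the rotation numbers of all the fixed points taken together, each $\alpha$ occurs exactly as often as $-\alpha$.
\end{mainthm}

For the weights of a circle action with isolated fixed points, the symmetry in the last sentence is a classical result of Hattori \cite{Ha}.

Give a line in $\C P^n$ area $1$. The Hamiltonian $\sum a_j|z_j|^2/|z|^2$ generates a true rotation $R_a$. If the differences $a_i-a_j$, $j\neq i$, are irrational, they are the rotation numbers of its $i$-th fixed point.

\begin{mainthm}\label{thm:cpn}
Let $H$ generate a Hamiltonian diffeomorphism $\varphi$ of $\C P^n$ with exactly $n+1$ periodic points. After adding a constant to $H$, one can find capped fixed points $\bar x_0,\dots,\bar x_n$ and numbers $a_0<\dots<a_n<a_0+1$, with sum zero and irrational differences, such that the following holds.
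\begin{enumerate}
\item[(a)] The actions and indices of all iterates are those of $R_a$:
$$\A(\bar x_i^k)=ka_i,\qquad \mu(\bar x_i^k)=\sum_{j\neq i}\big(2\lfloor k(a_i-a_j)\rfloor+1\big),\qquad k\geq1.$$
\item[(b)] The list of rotation numbers of $x_i$ and the list $(a_i-a_j)_{j\neq i}$ agree after all pairs $\{\alpha,-\alpha\}$ are deleted from both.
\item[(c)] If $2a_i\not\equiv a_j+a_l \pmod 1$ for all $j,l\neq i$, then $d\varphi_{x_i}$ is symplectically conjugate to the linearization of $R_a$ at its $i$-th fixed point. This condition always holds for at least two values of $i$.
\end{enumerate}
\end{mainthm}

In particular, every pseudo-rotation of $\C P^n$ has at least two irrationally elliptic fixed points.

If the relation of Theorem \ref{thm:balanced} fails, the defect acts as a twist condition. For a prime $p$, let $\mathcal O_p(\varphi)$ be the number of orbits (not points) of minimal period $p$.

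\begin{mainthm}\label{thm:pb}
Let $p$ be a prime. Suppose that $\varphi\in\mathrm{Ham}(M,\omega)$ has exactly $m=\dim H^*(M;\F_p)$ fixed points and that $\varphi^p$ is non-degenerate. Then
$$\mathcal O_p(\varphi)\ \geq\ \Big|\sum_{x\in\Fix\varphi}\big(\mu(\bar x^p)-p\,\mu(\bar x)\big)\Big|\ \geq\ p\,\Big|\sum_{x\in\Fix\varphi}\big(\mu(\bar x)-\hmu(\bar x)\big)\Big|-nm.$$
\end{mainthm}

On $S^2$ the first inequality gives exactly the number of orbits predicted by the Poincar\'e--Birkhoff theorem, see \S\ref{sec:sphere}. The proofs of Theorems \ref{thm:balanced} and \ref{thm:cpn} use the equivariant complex only for $p=2$.

\subsection{What remains of the conjecture}\label{sec:questions}
By Theorem \ref{thm:cpn}, the conjecture of \cite{GG22} holds in full unless three of the $a_j$ form an arithmetic progression modulo $1$. In that case $R_a$ has a pair of opposite rotation numbers at the middle point. Such a pair contributes nothing to the index of any iterate, and we do not show that $\varphi$ has the same pair.

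\begin{qssnonum}
a. Can a pseudo-rotation of $\C P^2$ with $a=(-\alpha,0,\alpha)$ have, at $x_1$, eigenvalues other than $e^{\pm2\pi i\alpha}$?\\
b. Is there a version of Theorem \ref{thm:pb} without the assumption on the number of fixed points?
\end{qssnonum}

\section{The torsion of a weighted complex}\label{sec:torsion}

\subsection{Degrees and volumes}
Let $\F$ be a field and $K=\F(u)$. For $f\in K$, we let $\deg f$ be \emph{twice} the usual degree, so that $\deg u=2$. The leading monomial of $f$ at $u=\infty$ is $\lt(f)$.

A \emph{weighted module} is a free $\F[u]$-module $C$ with a finite basis $e_i$ and real numbers $\deg e_i$. For $0\neq v=\sum f_ie_i$ in $C_K=C\otimes K$, set
$$\deg v=\max_i(\deg f_i+\deg e_i),\qquad \lt(v)=\sum_{\deg f_i+\deg e_i=\deg v}\lt(f_i)e_i.$$
Exterior and tensor powers of $C$ are weighted by adding degrees.

A family $v_1,\dots,v_r$ is \emph{reduced} if its leading terms are independent over $K$. In that case
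$$\deg\sum f_jv_j=\max_j(\deg f_j+\deg v_j),\qquad \lt(v_1\wedge\dots\wedge v_r)=\lt(v_1)\wedge\dots\wedge\lt(v_r).$$
A reduced family in a subspace $W\subset C_K$ extends to a reduced basis of $W$. Indeed, choose $r$ coordinates in which the $\lt(v_j)$, hence the $v_j$, have a non-zero minor. Any further vector of $W$ can be corrected by the $v_j$ so that these coordinates vanish, and its leading term is then independent of the $\lt(v_j)$. It follows that the span $\overline W$ of the leading terms of $W$ has the same dimension as $W$.

In a subquotient $W/W'$ of $C_K$, the degree of a class is the least degree of a representative. The \emph{volume} of a basis $v=(v_1,\dots,v_r)$ of $W/W'$ is
\begin{equation}\label{eq:vol}
\vol(v)=\min\Big\{\sum\deg w_j\ \Big|\ w_j\in W/W',\ w_1\wedge\dots\wedge w_r=v_1\wedge\dots\wedge v_r\Big\}.
\end{equation}
A reduced basis adapted to $W'\subset W$ shows that both minima exist, and gives the following properties. If $W'=0$, then $\vol(v)=\deg(v_1\wedge\dots\wedge v_r)$. A change of basis by a matrix $g$ adds $\deg\det g$ to the volume. Finally, volumes add in the exact sequence $0\to W'\to W\to W/W'\to0$.

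The \emph{height} $\hgt(W)$ of a subspace is the volume of any $\F[u]$-basis of $W\cap C$. It is well defined because the units of $\F[u]$ have degree zero.

\begin{lem}\label{lem:height}
$\hgt(W)\geq\hgt(\overline W)$.
\end{lem}
\begin{proof}
Let $w$ and $w_0$ be the exterior products of bases of $W\cap C$ and $\overline W\cap C$. Since $w$ is proportional to the product of a reduced basis of $W$, we have $\lt(w)=fw_0$ with $f\in K^\times$. The coordinates of $\lt(w)$ are polynomials. Those of $w_0$ are coprime polynomials, because $\overline W\cap C$ is a direct summand. Hence $f$ is a polynomial and $\deg w\geq\deg w_0$.
\end{proof}

\subsection{Weighted complexes}
A \emph{weighted complex} is a weighted module $C$ with an $\F[u]$-linear map $d$ such that $d^2=0$ and $\deg dv\leq\deg v+1$. No grading is required, and $H(C)=\ker d/\mathrm{im}\,d$. Let $d_0$ be the part of $d$ which is homogeneous of degree exactly $1$. Then $\overline C=(C,d_0)$ is a complex, graded by $\deg$, which we call the \emph{top complex}.

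\begin{dfn}
The \emph{torsion} $\tau(C)\in\R$ is the volume in $H(C_K)$ of any $\F[u]$-basis of the free part of $H(C)$. We write $\ell(C)$ for the dimension over $\F$ of the torsion submodule of $H(C)$.
\end{dfn}

As in \cite[\S2.1.1]{Ch}, the point is that homology over the fraction field has a preferred class of bases. Formula \eqref{eq:vol} gives a stability property: if there is a quasi-isomorphism $C\to C'$ over $\F[u]$ which raises degrees by at most $\epsilon$, then
\begin{equation}\label{eq:stable}
\tau(C')\leq\tau(C)+\epsilon\,\rk H(C).
\end{equation}

Let $B\subset Z\subset C_K$ be the boundaries and cycles of $d$, and $B_0\subset Z_0\subset C_K$ those of $d_0$.

\begin{lem}\label{lem:rank}
We have $\rk H(C)\leq\rk H(\overline C)$. If equality holds, then $\overline Z=Z_0$, $\overline B=B_0$, and $d\colon C_K/Z\to B$ raises the degree of every non-zero element by exactly $1$.
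\end{lem}
\begin{proof}
If $dv=0$, then $d_0\lt(v)=0$. If $v$ is homogeneous and $d_0v\neq0$, then $\lt(dv)=d_0v$. Thus $B_0\subset\overline B\subset\overline Z\subset Z_0$, which proves all but the last claim. For that, extend a reduced basis of $Z$ to one of $C_K$. A non-zero combination $v$ of the added vectors has the least degree in its class, and $\lt(v)\notin\overline Z=Z_0$. Hence $\deg dv=\deg v+1$.
\end{proof}

\begin{lem}\label{lem:isometry}
Let $f\colon C\to C'$ be a chain map raising degrees by at most $c$. Suppose that its homogeneous part of degree $c$ is a quasi-isomorphism $\overline C_K\to\overline{C'}_K$. Then $f$ induces an isomorphism $H(C_K)\to H(C'_K)$ which raises degrees by exactly $c$.
\end{lem}
\begin{proof}
Form the cone $C'\oplus C$, with differential $(v',v)\mapsto(dv'+fv,-dv)$ and with the weights of $C$ raised by $c-1$. Its top complex is acyclic over $K$. By Lemma \ref{lem:rank}, the cone is acyclic over $K$ and each non-zero cycle has a primitive of degree one less. Let $z'$ be a cycle of $C'_K$ and let $(v',v)$ be such a primitive of $(z',0)$. Then $v$ is a cycle, $[fv]=[z']$ and $\deg v\leq\deg z'-c$.
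\end{proof}

\subsection{Comparison with the top complex}

\begin{prop}\label{prop:compare}
If $\rk H(C)=\rk H(\overline C)$, then
$$|\tau(C)-\tau(\overline C)|\leq 2\ell(\overline C)-2\ell(C)\leq 2\ell(\overline C).$$
\end{prop}
\begin{proof}
Following Milnor \cite{Mi}, we build a basis of $C$ in three blocks: a basis $b$ of $B\cap C$, a lift $h$ of a basis of $(Z\cap C)/(B\cap C)$, and a lift $\tilde b$ of a basis of $C/(Z\cap C)$. The second quotient is the free part of $H(C)$, so
\begin{equation}\label{eq:difference}
\tau(C)=\hgt(Z)-\hgt(B).
\end{equation}
The determinant of $(b,h,\tilde b)$ with respect to $(e_i)$ is a unit of $\F[u]$. Therefore $\tilde b$ has volume $\sum\deg e_i-\hgt(Z)$ in $C_K/Z$. By Lemma \ref{lem:rank}, the volume of $d\tilde b$ is larger than this by $\dim B$.

On the other hand, $d\tilde b$ is a basis of $dC$, and $(B\cap C)/dC$ is the torsion submodule of $H(C)$. By the Smith normal form, the determinant of $d\tilde b$ with respect to $b$ has degree $2\ell(C)$. Comparing the two computations, we get
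\begin{equation}\label{eq:sum}
\hgt(Z)+\hgt(B)+2\ell(C)=\sum\deg e_i+\dim B.
\end{equation}

Equations \eqref{eq:difference} and \eqref{eq:sum} also hold for $\overline C$, which is its own top complex, and the right-hand side of \eqref{eq:sum} is the same for both. Set $\zeta=\hgt(Z)-\hgt(Z_0)$ and $\beta=\hgt(B)-\hgt(B_0)$. Then
$$\zeta-\beta=\tau(C)-\tau(\overline C),\qquad \zeta+\beta=2\ell(\overline C)-2\ell(C).$$
By Lemmas \ref{lem:height} and \ref{lem:rank}, $\zeta$ and $\beta$ are non-negative.
\end{proof}

\section{The equivariant Floer complex and its torsion}\label{sec:floer}

\subsection{Setting}
Fix a prime $p$. Set $\F=\F_p$ and $m=\dim H^*(M;\F)$, and write $[\omega]=2\lambda c_1$ with $\lambda>0$. Hamiltonians are one-periodic in time, $\|H\|=\max|H|$, and $H^k_t=kH_{kt}$ generates the $k$-th iterate of the time-one map $\varphi_H$.

Our conventions are cohomological. The Floer differential raises $\mu$ by one and increases $\A$. A critical point $x$ of Morse index $j$ of a $C^2$-small function $H$, with its constant capping, has $\A=H(x)$ and $\mu=j-n$. Angles are measured so that a plane rotation by $2\pi\alpha$, $\alpha\notin\Z$, has index $2\lfloor\alpha\rfloor+1$ and mean index $2\alpha$.

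A change of capping adds the same multiple of $2N$ to $\mu$, to $\hmu$ and to $\A/\lambda$. Hence the number
$$\deg x=\mu(\bar x)-\A(\bar x)/\lambda$$
depends only on the non-degenerate orbit $x$. We set the Novikov variable equal to $1$. The Floer complex $CF(H)$ is then a $\Z/2N$-graded vector space over $\F$ with one generator for each fixed point, and its cohomology has dimension $m$. The complex $CF(H)\otimes\F[u]$ is weighted, and we define
$$\tau(H)=\tau\big(CF(H)\otimes\F[u]\big).$$
Continuation maps and \eqref{eq:stable} give $|\tau(H)-\tau(H')|\leq m\|H-H'\|/\lambda$. So $\tau$ extends continuously to all Hamiltonians.

\subsection{The equivariant complex}
Let $\theta$ and $u$ be variables of degrees $1$ and $2$, and of action zero. (For $p=2$ they are $h$ and $h^2$, where $h$ is the variable of \cite{Se}.) If $\Z/p=\langle\sigma\rangle$ acts on a complex $V$, then $C(\Z/p;V)=V[u]\oplus\theta V[u]$ has the differential
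$$v\mapsto dv+\theta(1-\sigma)v,\qquad \theta v\mapsto-\theta\,dv+u(1+\sigma+\dots+\sigma^{p-1})v.$$
For $V=\F$, its cohomology is free on $1$ and $\theta$. For $V=\F[\Z/p]$, it is $\F[u]/(u)$.

Suppose that $\varphi_H^p$ is non-degenerate, which is a $C^\infty$-dense condition on $H$. We use the following facts. They are due to Seidel \cite{Se} for $p=2$ and to Shelukhin--Zhao \cite{SZ} for all $p$. For closed monotone manifolds, see Shelukhin \cite{Sh22}, and also \cite{CGG} when $p=2$.

\begin{itemize}
\item[(Complex)] The module $C_p(H)=CF(H^p)[u]\oplus\theta\,CF(H^p)[u]$ has an $\F[u]$-linear differential which raises the total index by $1$ and does not decrease action. Modulo $u$, it has $\theta\,CF(H^p)$ as a subcomplex, with quotient $CF(H^p)$. Its action-preserving part is the complex $C(\Z/p;V)$, where $V$ is spanned by the orbits of $H^p$, with zero differential and with $\Z/p$ acting by time shifts.
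\item[(Continuation)] For two such Hamiltonians, there is an $\F[u]$-linear homotopy equivalence $C_p(H)\to C_p(H')$ which preserves the index and decreases action by at most $p\|H-H'\|$.
\item[(Localization)] The equivariant pair-of-pants product is an $\F[u]$-linear chain map
$$\wp\colon C\big(\Z/p;CF(H)^{\otimes p}\big)\to C_p(H)$$
which raises the index by $(p-1)n$ and does not decrease action. Its action-preserving part becomes a quasi-isomorphism when $u$ is inverted.
\end{itemize}

These maps and the associated homotopies are often written over $\F[[u]]$. In the monotone case they are polynomial in $u$. Indeed, each has a fixed index and decreases action by a bounded amount, so it raises $\deg$ by a bounded amount.

Thus $C_p(H)$ is a weighted complex, and its top complex is its action-preserving part.

\begin{dfn}
The \emph{equivariant torsion} of $H$ is $\tau_p(H)=\tau(C_p(H))$.
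\end{dfn}

\subsection{Invariance}

\begin{prop}\label{prop:invariance}
The rank of $H(C_p(H))$ is $2m$. The function $\tau_p$ extends continuously to all Hamiltonians, and $\tau_p(H)-2p\,\tau(H)$ does not depend on $H$.
\end{prop}
\begin{proof}
Choose a reduced basis of $CF(H)$ over $\F$, homogeneous for the $\Z/2N$-grading and adapted to the boundaries and the cycles. It splits $CF(H)$ as $P\oplus E$, where $E$ is acyclic and $P$ is spanned by cycles $\xi_1,\dots,\xi_m$ with $\sum\deg\xi_i=\tau(H)$.

The tensor products of the basis vectors form a reduced basis of $CF(H)^{\otimes p}$. They split this complex equivariantly into three parts.
\begin{itemize}
\item The span of the products with a factor in $E$. It is acyclic, and its grading lifts to a bounded $\Z$-grading, since $E$ is a sum of two-term complexes. So its equivariant cohomology vanishes.
\item The span of the products of $\xi_i$'s which are not all equal. It is a free $\F[\Z/p]$-module, so its equivariant cohomology is torsion.
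\item The span of the $\xi_i^{\otimes p}$, on which the group acts trivially.
\end{itemize}
Hence the source of $\wp$ has cohomology over $K$ with basis $\xi_i^{\otimes p},\theta\xi_i^{\otimes p}$, of volume $2p\,\tau(H)+m$.

By (Localization) and Lemma \ref{lem:isometry}, the image of this basis is a basis of $H(C_p(H)_K)$, of volume $2p\,\tau(H)+m+2m(p-1)n$. This gives the rank. The volumes of two bases differ by the degree of a determinant, therefore
$$\tau_p(H)-2p\,\tau(H)\in\Z.$$
By (Continuation) and \eqref{eq:stable}, $\tau_p$ is Lipschitz for $\|\cdot\|$, so it extends. The difference above is then a continuous integer-valued function on the vector space of all Hamiltonians, hence a constant.
\end{proof}

\section{Torsion for perfect Hamiltonians}\label{sec:perfect}

\subsection{Computation of the torsion}
Suppose that the action spectrum of $G$ is finite modulo $2N\lambda$. For $a$ in the spectrum, let $HF^j_a(G)$ be the Floer cohomology of index $j$ in a small action window around $a$. If the fixed points are isolated, this is the sum of the local Floer cohomologies of the capped orbits of action $a$, see \cite{GG10}. For $G=0$, we have $HF^j_0(G)=H^{j+n}(M;\F)$.

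\begin{dfn}
Such a Hamiltonian $G$ is \emph{perfect} if $\sum_{a,j}\dim HF^j_a(G)=m$. Here and below, $a$ runs over representatives of the spectrum modulo $2N\lambda$.
\end{dfn}

\begin{prop}\label{prop:perfect}
\begin{enumerate}
\item[(a)] If $G$ is perfect, then $\tau(G)=\sum_{a,j}(j-a/\lambda)\dim HF^j_a(G)$.
\item[(b)] If $H^p$ is perfect, then $\tau_p(H)=2\tau(H^p)+m$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) Let $\epsilon$ be much smaller than the gaps in the spectrum of $G$. Choose a non-degenerate perturbation $G'$ whose actions all lie within $\epsilon$ of that spectrum. In the definition of $\deg$, replace each action by the nearest point of the spectrum. This rounding is monotone, so $CF(G')\otimes\F[u]$ is still a weighted complex. By \eqref{eq:stable}, its torsion changes by at most $m\epsilon/\lambda$.

The new top complex $\overline{CF}$ keeps the trajectories which stay in one window. Its cohomology is $\bigoplus HF^j_a(G)$, with $HF^j_a(G)$ in degree $j-a/\lambda$. After tensoring with $\F[u]$, this is free of rank $m$. By Proposition \ref{prop:compare}, the torsion is the sum of these degrees. Now let $G'\to G$ and $\epsilon\to0$.

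(b) Take $G=H^p$ and $G'=(H')^p$, and round the actions in $C=C_p(H')$ in the same way. By (Complex), $\overline C/u\overline C$ is an extension of $\overline{CF}$ by $\theta\,\overline{CF}$. Hence
\begin{equation}\label{eq:modu}
\dim_\F H(\overline C/u\overline C)\leq 2m.
\end{equation}
The module $H(\overline C)$ is graded, so it is the sum of a free module and of some number $t$ of modules $\F[u]/(u^i)$, $i\geq1$. The exact sequence of multiplication by $u$ shows that the left-hand side of \eqref{eq:modu} equals $\rk H(\overline C)+2t$. But $\rk H(\overline C)\geq2m$, by Lemma \ref{lem:rank} and Proposition \ref{prop:invariance}.

Therefore $H(\overline C)$ is free of rank $2m$, and \eqref{eq:modu} is an equality. It follows that $H(\overline C)/uH(\overline C)\cong H(\overline{CF})\oplus\theta H(\overline{CF})$ as graded spaces. Adding up the degrees and using (a), we find $\tau(\overline C)=2\tau(H^p)+m$. By Proposition \ref{prop:compare}, this is also the torsion of $C$ with the rounded weights. Let $H'\to H$ and $\epsilon\to0$.
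\end{proof}

\begin{thm}\label{thm:main}
Every Hamiltonian $H$ satisfies $\tau_p(H)=2p\,\tau(H)+m$.
\end{thm}
\begin{proof}
The Hamiltonian $0$ is perfect, and $\tau(0)=\sum_j j\dim H^{j+n}(M;\F)=0$ by Poincar\'e duality. So $\tau_p(0)=m$, and Proposition \ref{prop:invariance} concludes the proof.
\end{proof}

Comparing with Proposition \ref{prop:perfect}(b), we obtain:

\begin{cor}\label{cor:linear}
If $H^p$ is perfect, then $\tau(H^p)=p\,\tau(H)$.
\end{cor}

\subsection{Proof of Theorem \ref{thm:pb}}
Let $H$ generate $\varphi$. It is non-degenerate and perfect. By Theorem \ref{thm:main} and Proposition \ref{prop:perfect}(a), the complex $C=C_p(H)$ has torsion
$$\tau(C)=2\sum_{x}\big(p\,\mu(\bar x)-p\A(\bar x)/\lambda\big)+m.$$
The top complex is described by (Complex). Each fixed point $x$ of $\varphi$ contributes to $H(\overline C)$ a free module on $x^p$ and $\theta x^p$. Each orbit of minimal period $p$ contributes $\F[u]/(u)$. Thus $H(\overline C)$ has rank $2m$, and
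$$\ell(\overline C)=\mathcal O_p(\varphi),\qquad \tau(\overline C)=2\sum_x\big(\mu(\bar x^p)-p\A(\bar x)/\lambda\big)+m.$$
Proposition \ref{prop:compare} gives the first inequality. The second follows from $|\mu(\bar x^p)-p\,\hmu(\bar x)|\leq n$. \qed

\subsection{Rotation numbers and the proof of Theorem \ref{thm:balanced}}
For a fixed point $x$ of a pseudo-rotation, set
$$\delta_x(k)=\mu(\bar x^k)-k\,\hmu(\bar x).$$
This does not depend on the capping, and $|\delta_x(k)|\leq n$, see \cite{GG10}. Let $s(t)=2\lfloor t\rfloor+1-2t$. It is a one-periodic function, odd away from the integers.

\begin{lem}\label{lem:iteration}
The sequence $\delta_x(k)-\sum_\alpha s(k\alpha)$ is periodic in $k$, where $\alpha$ runs over the rotation numbers of $x$.
\end{lem}
\begin{proof}
For a path of symplectic matrices with non-degenerate endpoint, the index minus the mean index equals $\sum s(\alpha)$, summed over the eigenvalues $e^{2\pi i\alpha}$ of the first kind on the unit circle \cite{SaZ,Lo}. This proves the lemma when all iterates of $x$ are non-degenerate.

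In general we use the persistence of local Floer cohomology \cite[Theorem 1.1 and its proof]{GG10}. Let $y$ be an isolated fixed point, and suppose that no eigenvalue other than $1$ is an $l$-th root of unity. Then the local Floer cohomology of $y^l$ is a shift of that of $y$. The resulting change in $\mu-\hmu$ is the same as for the linearized map, restricted to the generalized eigenspaces with eigenvalue different from $1$.

Let $k_0$ be a common multiple of the orders of the roots of unity in the spectrum of $d\varphi_x$. Apply the above to $y=x^e$ and $l=k/e$, where $e=\gcd(k,k_0)$. We find that $\delta_x(k)$ is the sum of $\sum_\alpha s(k\alpha)$, of a constant depending only on $e$, and of terms $s(k\alpha')$ with $k_0\alpha'\in\Z$. The last two contributions depend only on $k$ modulo $k_0$.
\end{proof}

The next lemma says that indices determine Krein signatures; compare the index divisibility theorem of \cite{GG22}.

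\begin{lem}\label{lem:independent}
Let $\alpha_1,\dots,\alpha_r\in\R/\Z$ be irrational, with $\alpha_i\neq\pm\alpha_j$ for $i\neq j$. If $k\mapsto\sum n_js(k\alpha_j)$ is periodic, then all the $n_j$ vanish.
\end{lem}
\begin{proof}
The $l$-th Fourier coefficient of $s$ is $1/(\pi il)$ for $l\neq0$. Let $\alpha$ and $\gamma$ be irrational. Approximate $s$ in $L^2$ by trigonometric polynomials and use the equidistribution of $k\alpha$. This shows that the mean value over $k\geq1$ of $s(k\alpha)e^{-2\pi ik\gamma}$ is $1/(\pi il)$ if $\gamma=l\alpha$, and is zero if $\gamma\notin\Z\alpha$. For a periodic sequence in place of $s(k\alpha)$, the mean value is zero.

Discard the $\alpha_j$ with $n_j=0$, and suppose that some remain. By the hypotheses, the relation $\alpha_i\in\Z\alpha_j$ is a partial order on them. So some $\alpha_i$ is not a multiple of any other. Taking $\gamma=\alpha_i$ gives $n_i=0$, a contradiction.
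\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:balanced}]
Take $p=2$ and let $H$ generate $\varphi$. Every $H^k$ is perfect. With $S(k)=\sum_x\delta_x(k)$, Proposition \ref{prop:perfect}(a) reads
$$\tau(H^k)=S(k)+k\sum_x\big(\hmu(\bar x)-\A(\bar x)/\lambda\big).$$
Corollary \ref{cor:linear}, applied to $H^k$, gives $S(2k)=2S(k)$. Since $|S|\leq nm$, we conclude that
\begin{equation}\label{eq:S}
S(k)=0\quad\text{for all }k\geq1.
\end{equation}
For $k=1$ this is the equality of the two sums. As $H$ is perfect, the indices $\mu(\bar x)$ agree modulo $2N$ with the degrees of a basis of $H^{*+n}(M;\F_2)$, and these add up to zero.

By \eqref{eq:S} and Lemma \ref{lem:iteration}, the sum of $s(k\alpha)$ over all rotation numbers of all fixed points is periodic in $k$. Since $s(-k\alpha)=-s(k\alpha)$, Lemma \ref{lem:independent} shows that $\alpha$ and $-\alpha$ have the same multiplicity.
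\end{proof}

\section{Examples and proof of Theorem \ref{thm:cpn}}\label{sec:examples}

\subsection{The two-sphere}\label{sec:sphere}
Let $z\colon S^2\to[0,1]$ be the moment map of the standard circle action. Take $H=f(z)$, where $f''>0$ and $f'$ goes from $\alpha_0$ to $\alpha_1$, two irrational numbers in $(0,1)$. The only fixed points are the poles. Their $p$-th iterates have indices $-2\lfloor p\alpha_0\rfloor-1$ and $2\lfloor p\alpha_1\rfloor+1$. For any small perturbation $\varphi$ with $\varphi^p$ non-degenerate, Theorem \ref{thm:pb} gives
$$\mathcal O_p(\varphi)\geq2\big(\lfloor p\alpha_1\rfloor-\lfloor p\alpha_0\rfloor\big).$$
This is two orbits for each fraction $j/p$ between $\alpha_0$ and $\alpha_1$. Each invariant circle with such a rotation number can be broken into exactly two orbits, so the bound is attained.

\subsection{A set of data on $\C P^2$ that does not occur}
Let $\alpha$ be small and irrational. Consider three hypothetical fixed points with rotation numbers
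$$(\alpha,\alpha),\qquad(\alpha,-2\alpha),\qquad(-2\alpha,-2\alpha).$$
With $I=2\lfloor k\alpha\rfloor+1$ and $J=2\lfloor2k\alpha\rfloor+1$, their $k$-th iterates have indices $2I$, $I-J$ and $-2J$. For the rotation with $a=(-\alpha,0,\alpha)$, the indices are $I+J$, $0$ and $-I-J$. The two triples differ by the common even integer $I-J$. Since the Floer cohomology of $\C P^2$ is $2$-periodic, its grading excludes these data for no value of $k$. Theorem \ref{thm:balanced} does exclude them, as $\alpha$ occurs three times and $-\alpha$ does not occur.

\subsection{Projective spaces}\label{sec:cpn}
Here $\lambda=1/(2n+2)$ and $\F=\F_2$. Let $\varphi=\varphi_H$ have exactly $n+1$ periodic points. We recall two known results on Hamiltonian diffeomorphisms of $\C P^n$.
\begin{itemize}
\item If $\varphi_G$ has isolated fixed points, its spectral invariants $c_j(G)$, $j\in\Z$, satisfy $c_j<c_{j+1}$ and $c_{j+n+1}=c_j+1$. Each $c_j$ is the action of a capped orbit whose local Floer cohomology is non-zero in degree $2j-n$. See \cite{GG09,GG18}.
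\item If there are only finitely many periodic points, the dimensions of the local Floer cohomologies of the fixed points add up to $n+1$, over any field. See \cite{Sh22} and \cite{Al}.
\end{itemize}
The first result shows that all $n+1$ periodic points of $\varphi$ are fixed. It also shows that the capped orbits of $H^k$ correspond bijectively to the numbers $c_j(H^k)$. The second then shows that each has one-dimensional local Floer cohomology, so the orbit of action $c_j(H^k)$ has index $2j-n$. In particular, Theorem \ref{thm:balanced} applies to $\varphi$ and its iterates.

\begin{proof}[Proof of Theorem \ref{thm:cpn}]
\noindent\textit{Step 1: Normalization.}\\
The number $\A(\bar x)-\lambda\hmu(\bar x)$ is the same for all fixed points \cite{GG09,GG18}. Indeed, it is independent of the capping and homogeneous under iteration. Hence $k$ times this number lies within $1+2n\lambda$ of $c_0(H^k)$, for every $x$ and $k$. Add a constant to $H$ so that $\A=\lambda\hmu$ on all capped orbits of all iterates. Theorem \ref{thm:balanced} now gives
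$$\sum_{j=0}^nc_j(H^k)=\lambda\sum_{j=0}^n(2j-n)=0.$$
Since $c_{j+n+1}=c_j+1$, it follows that
\begin{equation}\label{eq:window}
\sum_{j=l}^{l+n}c_j(H^k)=l\qquad\text{for all }l\in\Z,\ k\geq1.
\end{equation}
Set $a_i=c_i(H)$ for $0\leq i\leq n$, and let $\bar x_i$ be the capped orbit of action $a_i$. Then $\sum a_i=0$. For each $k$, the actions $ka_i$ are distinct modulo $1$, so the differences $a_i-a_j$ are irrational.

\medskip
\noindent\textit{Step 2: Indices.}\\
Write $ka_i=c_l(H^k)$, so that $\mu(\bar x_i^k)=2l-n$. The numbers $c_l(H^k),\dots,c_{l+n}(H^k)$ are the points of the spectrum in $[ka_i,ka_i+1)$. These are $ka_j-\lfloor k(a_j-a_i)\rfloor$, for $0\leq j\leq n$. By \eqref{eq:window},
$$l=-\sum_{j\neq i}\lfloor k(a_j-a_i)\rfloor=\sum_{j\neq i}\big(\lfloor k(a_i-a_j)\rfloor+1\big).$$
This proves (a).

\medskip
\noindent\textit{Step 3: Rotation numbers.}\\
We have $\hmu(\bar x_i)=(2n+2)a_i=2\sum_{j\neq i}(a_i-a_j)$. So (a) says that
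$$\delta_{x_i}(k)=\sum_{j\neq i}s\big(k(a_i-a_j)\big).$$
By Lemmas \ref{lem:iteration} and \ref{lem:independent}, the multiplicity of $\alpha$ minus that of $-\alpha$ is the same in the two lists, for every $\alpha$. This proves (b).

\medskip
\noindent\textit{Step 4: Linearization.}\\
The condition in (c) says that the list $(a_i-a_j)_{j\neq i}$ contains no pair $\{\alpha,-\alpha\}$. This list has $n$ entries, and $x_i$ has at most $n$ rotation numbers. By (b), the two lists coincide. Hence all eigenvalues of $d\varphi_{x_i}$ lie on the unit circle and are Krein definite. Such a map is symplectically conjugate to the diagonal unitary map with the same rotation numbers \cite{Lo}.

Finally, the $a_j$ are distinct in the $\Q$-vector space $\R/\Q$. Choose a $\Q$-linear map $\R/\Q\to\R$ which separates them. The two indices $i$ where it is largest and smallest satisfy the condition in (c).
\end{proof}

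\end{document}
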